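\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.6in},centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A porous medium equation with arbitrary data]{An inhomogeneous porous medium equation \\ with arbitrary data: global existence \\ and Runge approximation}
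\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\rho u_t=\Delta(|u|^{m-1}u)$, $m>1$, either with $\rho\equiv1$ in dimension $N\ge2$ or with a measurable radial weight, possibly singular at the origin, in dimension $N\ge3$. For constant and power-type weights, nonnegative solutions are known to exist only if the initial datum obeys a polynomial growth bound, and they may blow up in finite time. We prove that both restrictions disappear when solutions are allowed to change sign: \emph{every} locally integrable function is the initial datum of infinitely many global-in-time weak solutions, locally bounded for $t>0$. This follows from a nonlinear Runge theorem. If the time sections of an open set have no holes, then any solution in that set is a limit of global solutions, whose common initial datum can be prescribed at will. For $\rho\equiv1$ the topological condition is also necessary, so that the Runge sets of the porous medium equation are characterized exactly as those of the heat equation.
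\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about sign-changing solutions of the Cauchy problem
\begin{equation}\label{wpme}
\begin{cases}
\rho\,u_t=\Delta\!\left(u^m\right) & \text{in } \R^N\times(0,+\infty)\,,\\
u=u_0 & \text{on } \R^N\times\{0\}\,,
\end{cases}
\end{equation}
where $m>1$ and $u^m:=|u|^{m-1}u$, and about how large $u_0$ may be at infinity. In dimension $N\ge3$ we assume that $\rho$ is a \emph{radial} measurable function such that, for some $\gamma\in[0,2)$ and every $R>0$,
\begin{equation}\label{weight}
c_R\le\rho(x)\le C_R\,|x|^{-\gamma}\qquad\text{for a.e. } x\in B_R\,,
\end{equation}
with $c_R,C_R>0$. Nothing is required as $|x|\to+\infty$. We also allow $N=2$, in which case we take $\rho\equiv1$. The weight plays the role of the density of a heterogeneous medium, as in \cite{KR}, but to the best of our knowledge our results are new already for the classical porous medium equation $\rho\equiv1$.

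The theory of large data for the heat equation has two sides. Widder \cite{Wid} showed that a nonnegative solution is determined by its initial trace, and that the latter must satisfy a Gaussian growth bound. For solutions of arbitrary sign, Tychonoff \cite{Tyc} showed that uniqueness fails. The full extent of this flexibility is expressed by a theorem of Jones \cite{Jon}: every solution in an open set $\cO\subset\R^{N+1}$ is a locally uniform limit of entire solutions if and only if no time section of the complement of $\cO$ has a compact component. We refer to \cite{Diaz} for pairs of open sets and to \cite{EGP} for variable coefficients. Combined with superposition, such approximation results produce solutions for initial data of arbitrary growth.

For the porous medium equation the first side is well understood. B\'enilan, Crandall and Pierre \cite{BCP} solved the Cauchy problem with $\rho\equiv1$, locally in time, for data satisfying the case $\gamma=0$ of
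\begin{equation}\label{growth}
\sup_{R\ge1}\,R^{-\frac{2-\gamma}{m-1}-N+\gamma}\int_{B_R}|u_0|\,\rho\,dx<+\infty\,.
\end{equation}
Aronson and Caffarelli \cite{AC} proved that this bound is necessary for nonnegative solutions, and Dahlberg and Kenig \cite{DK} that such solutions are unique. Muratori and Petitt \cite{MP} obtained existence under \eqref{growth}, and uniqueness in a corresponding growth class, when $N\ge3$ and
\begin{equation}\label{weight-MP}
c\,(1+|x|)^{-\gamma}\le\rho(x)\le C\,|x|^{-\gamma}\,.
\end{equation}
For radial weights they also exhibited data of critical growth whose solutions blow up everywhere in finite time. They asked whether \eqref{growth} is optimal, at least for nonnegative solutions, and this was confirmed by Grillo, Muratori, Petitt and Simonov \cite{GMPS}, who completed the Widder theory under \eqref{weight-MP}.

Much less is known about the second side. V\'azquez \cite{V90} constructed oscillating self-similar solutions, among them nontrivial ones with zero initial trace (see also \cite[Section 12.8]{V07}), and every harmonic function $h$ gives a stationary solution $h^{1/m}$. Hence \eqref{growth} is not necessary for signed solutions. These are special examples, however, and they cannot be superposed. We are not aware of any existence theorem for general data violating \eqref{growth}, for instance for $u_0(x)=e^{|x|}$. Nor do we know of a Runge theorem for a degenerate diffusion equation; the nonlinear result of \cite{GT} concerns Burgers' equation, which is linearized by the Cole--Hopf transformation.

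Here we determine the class of admissible data when no sign is imposed on the solution, and we establish the analogue of Jones' theorem. More precisely:
\begin{itemize}
\item Every $u_0\in L^1_\loc(\R^N,\rho)$ gives rise to infinitely many solutions of \eqref{wpme}, defined \emph{for all} $t>0$ (Theorem \ref{thm-exi});
\item Every solution in an open set satisfying Jones' condition is a limit of global solutions, all with the same \emph{arbitrarily prescribed} initial datum (Theorem \ref{thm-runge});
\item For $\rho\equiv1$, Jones' condition is necessary (Theorem \ref{thm-nec}).
\end{itemize}
Our solutions are locally bounded and have locally finite energy for $t>0$, and they are continuous there if $\rho\equiv1$. Thus the phenomenon is due to their behavior at infinity, and not to a weak notion of solution. We do not cover $N=1$ or general non-radial weights, see Remark \ref{rem-sym}.

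The linear proofs rest on duality and unique continuation, and neither is available for \eqref{wpme}. Our starting point is that, wherever $|u|$ is very large, the diffusion is so fast that $u^m$ is nearly harmonic: such a region behaves like a perfect conductor. We build exact, rapidly oscillating solutions that are huge in a prescribed moving region and tiny outside it. By perturbing them we reduce the displacement of a source for the nonlinear equation to the same problem for the Laplacian.

Several ideas are borrowed. The sweeping of poles goes back to Runge, and its proof by duality to Lax \cite{Lax} and Malgrange \cite{Mal}; see \cite{EGP} for a parabolic version. Working near a large trajectory that starts from rest and comes back to it is the principle of Coron's return method \cite{Cor}, applied to slow diffusion in one dimension in \cite{CDDM}. Our stability estimate comes from the $H^{-1}$ monotonicity of Brezis \cite{Bre}. The new ingredients are the localized conductors of Lemma \ref{lem-cond} and the way they are used in Proposition \ref{pro-push}, which leaves the solution almost untouched elsewhere.

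\medskip

Section \ref{prelim} contains the definitions and the statements. In Section \ref{moving} we construct the conductors and show how they displace sources. Theorems \ref{thm-exi} and \ref{thm-runge} are proved in Section \ref{existence}, and Theorem \ref{thm-nec} in Section \ref{necessity}. Three auxiliary results are deferred to Appendix \ref{app}.

\section{Preliminary material and statements of the main results}\label{prelim}

Throughout the paper $m>1$, and we work under the following hypothesis:
\begin{equation}\label{H}\tag{H}
\text{either $N\ge3$ and $\rho$ is radial and satisfies \eqref{weight}, or $N=2$ and $\rho\equiv1$.}
\end{equation}

\subsection{Functional setting}
We write $B_R(y)$ for the open ball of radius $R$ centered at $y$, and $B_R:=B_R(0)$. The symbol $L^q(E,\rho)$ denotes the Lebesgue space with respect to $\rho\,dx$ or $\rho\,dxdt$, according to whether $E\subset\R^N$ or $E\subset\R^{N+1}$. In the latter case $E(t):=\{x:(x,t)\in E\}$. Two exponents will recur:
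\[
p:=\frac{m+1}{m}\in(1,2)\,,\qquad \beta:=\frac{m-1}{m}\in(0,1)\,.
\]

Let $B$ be a ball. By \eqref{weight} and interpolation between the inequalities of Sobolev and Hardy,
\begin{equation}\label{sobolev}
\left(\int_B|\varphi|^{2s}\rho\,dx\right)^{\frac1s}\le C\int_B|\nabla\varphi|^2\,dx\qquad\forall\varphi\in H^1_0(B)\,,
\end{equation}
where $s=\frac{N-\gamma}{N-2}>1$ if $N\ge3$, and $s=2$ if $N=2$. In particular $H^1_0(B)\hookrightarrow L^2(B,\rho)$, and $\xi\mapsto\rho\,\xi$ maps $L^2(B,\rho)$ continuously into $H^{-1}(B)$. We endow $H^1_0(B)$ with the norm $\|\nabla\cdot\|_{L^2}$ and $H^{-1}(B)$ with the dual norm, and we let $G:H^{-1}(B)\to H^1_0(B)$ be the inverse of $-\Delta$. Since $\gamma<2$, the function $G\rho$ is bounded.

\begin{den}\label{defsol}
Let $\cO\subset\R^{N+1}$ be open. A \emph{solution in $\cO$} is a function $u\in L^\infty_\loc(\cO)$ such that $\nabla u^m\in L^2_\loc(\cO)$ and $\rho u_t=\Delta(u^m)$ in $\mathcal D'(\cO)$. A \emph{global solution of \eqref{wpme}} is a solution in $\R^N\times(0,+\infty)$ such that
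\[
u\in C\!\left([0,+\infty);L^1_\loc(\R^N,\rho)\right),\qquad u(0)=u_0\,.
\]
A sequence of solutions $u_j$ \emph{converges to $u$ in $\cO$} if it is uniformly bounded on each compact subset of $\cO$ and $u_j\to u$ in $L^1_\loc(\cO)$.
\end{den}

Global solutions are in particular solutions in the sense of \cite[Definition 2.1]{MP}. If $\rho\equiv1$, solutions have a local modulus of continuity that depends only on their local $L^\infty$ norm \cite{DiB}. In that case the above convergence is just locally uniform convergence.

\subsection{Existence and approximation results}

\begin{thm}[Existence]\label{thm-exi}
Let $m>1$ and let \eqref{H} hold. For every $u_0\in L^1_\loc(\R^N,\rho)$, problem \eqref{wpme} has infinitely many global solutions. If $u_0\in L^\infty_\loc(\R^N)$, they can be taken in $L^\infty_\loc(\R^N\times[0,+\infty))$.
\end{thm}

The set of these solutions is in fact very large. For an open set $\cO\subset\R^N\times(0,+\infty)$, consider Jones' condition:
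\begin{equation}\label{J}\tag{J}
\text{for every $t>0$, no connected component of $\R^N\setminus\cO(t)$ is compact.}
\end{equation}

\begin{thm}[Runge approximation]\label{thm-runge}
Let $m>1$ and let \eqref{H} hold. Let $\cO\subset\R^N\times(0,+\infty)$ be an open set satisfying \eqref{J}, let $u^*$ be a solution in $\cO$, and let $u_0\in L^1_\loc(\R^N,\rho)$. Then there is a sequence of global solutions of \eqref{wpme}, all with initial datum $u_0$, that converges to $u^*$ in $\cO$.
\end{thm}

No relation between $u_0$ and $u^*$ is assumed, and $\cO$ need not be bounded or connected. Taking for $\cO$ a strip, we obtain the following.

\begin{cor}\label{cor-dense}
Let $m>1$, let \eqref{H} hold, and fix $u_0\in L^1_\loc(\R^N,\rho)$ and $T\in(0,+\infty]$. Then every solution in $\R^N\times(0,T)$ is a limit of global solutions with initial datum $u_0$.
\end{cor}

For example, every solution in $\R^N\times(0,+\infty)$ is a limit of Tychonoff-type solutions, that is, of solutions with zero initial datum. Likewise, each of the blow-up solutions of \cite{MP} is, before its blow-up time, a limit of global solutions with the same initial datum.

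\begin{thm}[Necessity of \eqref{J}]\label{thm-nec}
Let $m>1$, $N\ge2$ and $\rho\equiv1$. If an open set $\cO\subset\R^N\times(0,+\infty)$ does not satisfy \eqref{J}, then there is a solution in $\cO$ which is not the limit in $\cO$ of any sequence of solutions in $\R^N\times(0,+\infty)$.
\end{thm}

\begin{oss}\rm
Suppose that $N\ge3$ and that \eqref{weight-MP} also holds. By \cite{GMPS}, at most one of the solutions of Theorem \ref{thm-exi} is nonnegative. If $u_0\ge0$ violates \eqref{growth}, then all of them take negative values in every strip $\R^N\times(0,T)$. Theorem \ref{thm-exi} also shows that the growth assumptions in the uniqueness theorems of \cite{BCP,MP} cannot be dropped for \emph{any} initial datum. This is in contrast with the range $0<m<1$, where strong solutions are unique regardless of their growth \cite{HP}.
\end{oss}

\begin{oss}\label{rem-sym}\rm
The symmetry of $\rho$ is used only in Lemma \ref{lem-cond}, to keep the nodal set of an oscillating solution fixed. We do not know whether Theorems \ref{thm-exi} and \ref{thm-runge} hold for all measurable weights satisfying \eqref{weight}. The same lemma needs an angular variable, which excludes $N=1$. Finally, our construction is qualitative and gives no bound on the growth of the solutions.
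\end{oss}

\section{Moving the sources}\label{moving}

In this section we fix a ball $B$ centered at the origin and a time $T\in(0,+\infty)$, and we set
\[
Q:=B\times(0,T)\,,\qquad \cX:=L^2\!\left((0,T);H^1_0(B)\right),\qquad \cX':=L^2\!\left((0,T);H^{-1}(B)\right).
\]
The operator $G$ is understood to act at each fixed time.

\subsection{Outline of the strategy}
After a cut-off, a local solution becomes a solution in $Q$ of the equation $\rho u_t=\Delta(u^m)+f$, with a source $f$ supported away from the compact set we are interested in. We want to move $f$ close to $\partial B$ without changing much the solution on that compact set. This is done in finitely many steps. In each of them, a source supported in a small region $D$ is replaced by a source supported near a single point $y\in\partial D$. For this purpose we add to the solution a large oscillating one, which turns a growing part of $D$ into a conductor and then withdraws towards $y$. The harmonic flux carried by the conductor reproduces the effect of the source, and it also rebuilds the original solution behind the withdrawing front. The errors are controlled by Lemma \ref{lem-defect}, whose constant does not depend on the size of the functions involved.

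\subsection{Dirichlet problems and a stability estimate}
We recall the standard solvability result in bounded domains. Let $\Omega$ be a ball or an annulus, let $h$ be smooth on $\overline\Omega\times[t_1,t_2]$, and let $u_0\in L^\infty(\Omega)$ and $f\in C_c^\infty(\Omega\times(t_1,t_2))$. Then there is a unique bounded function $u\in C([t_1,t_2];L^1(\Omega,\rho))$ such that
\begin{equation}\label{dirichlet}
\rho u_t=\Delta(u^m)+f\,,\qquad u^m-h\in L^2\!\left((t_1,t_2);H^1_0(\Omega)\right),\qquad u(t_1)=u_0\,.
\end{equation}
See \cite{AL} and \cite[Chapters 5 and 6]{V07}, and \cite{RV,GMPo} for weighted equations. The solution is obtained by implicit time discretization, where $\rho$ enters only as a reference measure. Uniqueness and comparison are recalled in Proposition \ref{pro-kato}.

We let $S(u_0,f)$ denote the solution of \eqref{dirichlet} in $Q$ with $h=0$. If $u_i=S(u_{0i},f)$ for $i=1,2$, then
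\begin{equation}\label{L1}
\sup_{t\in[0,T]}\int_B|u_1(t)-u_2(t)|\,\rho\,dx+\iint_Q|u_1^m-u_2^m|\,\rho\,dxdt\le\left(1+\|G\rho\|_{\infty}\right)\int_B|u_{01}-u_{02}|\,\rho\,dx\,.
\end{equation}
Indeed, the first term is bounded by the $L^1$-contraction of Proposition \ref{pro-kato}. For the second one, by comparison we may replace the data by their maximum and their minimum, and then we test the difference of the two equations with $G\rho\ge0$. Note that the constant in \eqref{L1} does not depend on $f$.

The next lemma estimates the distance between a solution and a pair $(w,\psi)$ that satisfies the conservation law but not the constitutive relation $\psi=w^m$. The violation is measured by
\[
\cE(a,b):=\min\left\{|b|^p,\ |a|^{1-m}\,b^2\right\},\qquad a,b\in\R\,,
\]
with $\cE(0,b):=|b|^p$. The point is that $\cE(a,b)\to0$ as $|a|\to+\infty$.

\begin{lem}\label{lem-defect}
Let $w\in L^\infty(Q)$, $\psi\in\cX$ and $F\in\cX'$ satisfy $\rho w_t=\Delta\psi+F$ in $Q$. Let $u=S(u_0,f)$. Then
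\[
\iint_Q|u-w|^{m+1}\rho\le C\left(\left\|\rho u_0-\rho w(0)\right\|_{H^{-1}}^2+\|f-F\|_{\cX'}^2+\iint_Q\cE(w,\psi-w^m)\,\rho\right),
\]
where $C$ depends only on $m$ and $T$.
\end{lem}

\begin{proof}
The function $e:=\rho\,(u-w)$ belongs to $H^1((0,T);H^{-1}(B))$, and $e_t=\Delta(u^m-\psi)+f-F$. Therefore
\[
\frac12\frac{d}{dt}\|e\|_{H^{-1}}^2+\int_B(u-w)(u^m-w^m)\,\rho=\int_B(u-w)(\psi-w^m)\,\rho+(e,f-F)_{H^{-1}}\,.
\]
By homogeneity, there is $c=c(m)>0$ such that
\[
(u-w)(u^m-w^m)\ge c\left(|u-w|^{m+1}+|w|^{m-1}|u-w|^2\right).
\]
Applying Young's inequality with each of the two terms on the right, and keeping the better bound, we find
\[
|u-w|\,|\psi-w^m|\le\tfrac12\,(u-w)(u^m-w^m)+C\,\cE(w,\psi-w^m)\,.
\]
The conclusion follows from Gronwall's lemma.
\end{proof}

\subsection{A key family of oscillating solutions}
Let $y\in\R^N\setminus\{0\}$. A two-dimensional linear subspace $\Pi\subset\R^N$ is called \emph{admissible at $y$} if either $N=2$, or $N\ge3$ and $\Pi\perp y$. By \eqref{H}, $\rho$ is then invariant under the reflection in any hyperplane containing $y+\Pi^\perp$. Let $\pi$ be the orthogonal projection onto $\Pi$, and let $(r,\vartheta)$ be polar coordinates of $\pi(x-y)$. For $x\ne y$ and $\lambda>0$ we set
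\[
\sigma(x):=\frac{|x-y|^2}{r}\in(0,+\infty]\,,\qquad D_\lambda=D_\lambda(y,\Pi):=\{x\neq y:\ \sigma(x)<\lambda\}\,.
\]
The open set $D_\lambda$ is a punctured disk if $N=2$ and a solid horn torus if $N=3$. Since $\sigma(x)\ge|x-y|$, we have $D_\lambda\subset B_\lambda(y)$. Moreover, $\sigma$ is homogeneous of degree one with respect to $x-y$.

\begin{lem}[Conductors]\label{lem-cond}
Let $\overline B_{2d}(y)\subset B\setminus\{0\}$, let $\Pi$ be admissible at $y$, and let $0<\delta<d/4$. Let $I\Subset(0,T)$ be an open interval, and let $\lambda:\R\to[\delta/4,d]$ be smooth and equal to $\delta/4$ outside a compact interval $J\subset I$. Set
\begin{equation}\label{def-C}
\cC:=\left\{(x,t)\in Q:\ |x-y|>\delta\,,\ \sigma(x)<\lambda(t)\right\}\subset B_d(y)\times J\,.
\end{equation}
Then there exist $z_k\in L^\infty(Q)$, compactly supported in $B_{2d}(y)\times I$ and with $z_k^m\in\cX$, and $g_k\in C_c^\infty(B_{2\delta}(y)\times I)$ such that, as $k\to\infty$:
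\begin{enumerate}[\rm(i)]
\item $\rho\,\partial_tz_k-\Delta(z_k^m)-g_k\to0$ in $\cX'$;
\item $|z_k|\to+\infty$ in measure in $\cC$;
\item $z_k$ is uniformly bounded in $Q\setminus\cC$ and tends to $0$ a.e.~there.
\end{enumerate}
\end{lem}

\begin{proof}
We split the proof into three steps.

\medskip
\noindent\textsc{Step 1} (The exact solution).

The function
\[
H_k(x):=\frac{r^k\cos(k\vartheta)}{|x-y|^{2k+N-2}}
\]
is the Kelvin transform of a harmonic polynomial, hence it is harmonic in the annulus $A:=\{\delta/2<|x-y|<2d\}$. It is homogeneous of degree $-(k+N-2)$ in $x-y$, so that
\begin{equation}\label{grad-H}
|\nabla H_k|\ge\frac{k}{2d}\,|H_k|\qquad\text{in } A\,.
\end{equation}
Put
\begin{equation}\label{def-h}
h(x,t):=\lambda(t)^k\,H_k(x)=\left(\frac{\lambda(t)}{\sigma(x)}\right)^{k}\frac{\cos(k\vartheta)}{|x-y|^{N-2}}\,,
\end{equation}
and let $U$ be the solution of \eqref{dirichlet} in $A\times I$ with $f=0$ and $U^m=h$ on the whole parabolic boundary. The zero set of $H_k$ consists of $k$ hyperplanes containing $y+\Pi^\perp$. The reflection in any of them preserves $A$ and $\rho$ and changes the sign of $h$. By uniqueness it also changes the sign of $U$, so $U^m$ has zero trace on these hyperplanes. Thus $U^m=h$ on the parabolic boundary of $W\times I$, for every component $W$ of $\{x\in A:H_k(x)\ne0\}$.

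\medskip
\noindent\textsc{Step 2} (Barriers).

Recall that $\rho$ is bounded in $A$. We claim that
\begin{equation}\label{pressure}
\left||U|^{m-1}-|h|^\beta\right|\le\eps_k:=\frac{1+4d^2\left\|\rho\,\lambda'/\lambda\right\|_{L^\infty(A\times I)}}{k}\qquad\text{in } A\times I\,.
\end{equation}
By symmetry it is enough to consider a component $W$ where $H_k>0$. Comparison with stationary solutions gives $0\le U^m\le d^kH_k$ in $W\times I$. For $e=\pm\eps_k$ define
\[
U_e:=\left(h^\beta+e\right)_+^{\frac1{m-1}},\qquad\text{so that}\qquad U_e^m=P(h)\,,\quad P(s):=\left(s^\beta+e\right)_+^{\frac1\beta}.
\]
Where $s^\beta+e>0$ we have
\[
P'(s)=\left(1+e\,s^{-\beta}\right)^{\frac1{m-1}},\qquad P''(s)=-\frac em\left(s^\beta+e\right)^{\frac{2-m}{m-1}}s^{\beta-2}\,.
\]
Since $\Delta h=0$ and $h_t=k\,h\,\lambda'/\lambda$, it follows that
\begin{equation}\label{barrier}
\rho\,\partial_tU_e-\Delta(U_e^m)=\frac{h^\beta}{m}\left(h^\beta+e\right)^{\frac{2-m}{m-1}}\left[k\,\rho\,\frac{\lambda'}{\lambda}+e\,\frac{|\nabla H_k|^2}{H_k^2}\right]\qquad\text{where } h^\beta+e>0\,.
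\end{equation}
By \eqref{grad-H} and the choice of $\eps_k$, the bracket has the sign of $e$.

Let $e=-\eps_k$. Then $P\in W^{2,1}_\loc$ and $P^{1/m}\in W^{1,1}_\loc$, while $\nabla h\ne0$ on the level set $h^\beta=\eps_k$. Hence no singular term arises on that level set, and $U_e$ is a weak subsolution in $W\times I$. As $U_e^m\le h$, Proposition \ref{pro-kato} yields $U_e\le U$.

Let now $e=\eps_k$. At the points of $W$ where $d^kH_k\le\eps_k^{1/\beta}$ we already know that $U\le U_e$. In the open set $\{x\in W:d^kH_k>\eps_k^{1/\beta}/2\}$ the function $U_e$ is a supersolution, smooth up to the boundary, and $U_e^m\ge U^m$ on the parabolic boundary. Hence $U\le U_e$ there as well, and \eqref{pressure} is proved.

\medskip
\noindent\textsc{Step 3} (Localization).

Choose smooth functions $\eta_1(x)$ and $\eta_2(x,t)$ with values in $[0,1]$ as follows: $\eta_1$ vanishes exactly on $\overline B_\delta(y)$ and equals $1$ outside $B_{3\delta/2}(y)$, while $\eta_2$ is compactly supported in $B_{2d}(y)\times I$ and equals $1$ near $\overline B_d(y)\times J$. Set $\eta:=\eta_1\eta_2$ and $z_k:=\eta\,U$, extended by zero to $Q$.

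In $\cC$ we have $\eta>0$ and $\lambda/\sigma>1$, and the part of $\cC$ where $|\cos(k\vartheta)|<1/k$ has measure $O(1/k)$. Hence (ii) follows from \eqref{def-h} and \eqref{pressure}. At almost every point of $Q\setminus\cC$, either $\eta=0$ or $\lambda/\sigma<1$, and the same formulas give (iii).

To prove (i), we write
\[
F_k:=\rho\,\partial_tz_k-\Delta(z_k^m)=\rho\,\eta_t\,U+\eta\,\Delta(U^m)-\Delta(\eta^mU^m)\in\cX'\,.
\]
This distribution vanishes where $\eta$ is locally equal to $0$ or to $1$. Its support is therefore contained in $\Sigma_1\cup\Sigma_2$, where $\Sigma_1\subset B_{2\delta}(y)\times I$ and
\[
\Sigma_2\subset\mathcal U:=(A\times I)\setminus\left(\overline B_d(y)\times J\right)
\]
are compact sets independent of $k$. In $\mathcal U$ we have $\lambda/\sigma<1$, so $U\to0$ locally uniformly in $\mathcal U$ by \eqref{def-h} and \eqref{pressure}. By the energy inequality \eqref{caccioppoli}, also $\nabla U^m\to0$ in $L^2_\loc(\mathcal U)$. Consequently, if $\chi\in C_c^\infty(B_{2\delta}(y)\times I)$ equals $1$ near $\Sigma_1$, then $(1-\chi)F_k\to0$ in $\cX'$. It remains to let $g_k$ be a mollification of $\chi F_k$ such that $\|g_k-\chi F_k\|_{\cX'}<1/k$.
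\end{proof}

\subsection{Displacement of a source}
The following proposition is the core of the paper. Observe that the approximation also holds \emph{inside} $B_{2d}(y)$ once the time interval $I$ has elapsed.

\begin{pro}\label{pro-push}
Let $\overline B_{2d}(y)\subset B\setminus\{0\}$, let $\Pi$ be admissible at $y$, let $0<\delta<d/4$, and let $I\Subset(0,T)$ be an open interval. Let $u_0\in L^\infty(B)$, $f_0\in C_c^\infty(Q)$ and $f_1\in C_c^\infty(D_d(y,\Pi)\times I)$. Then for every $\eps>0$ there exists $g\in C_c^\infty(B_{2\delta}(y)\times I)$ such that
\[
\iint_{Q\setminus(B_{2d}(y)\times I)}\left|S(u_0,f_0+g)-S(u_0,f_0+f_1)\right|^{m+1}\rho\,dxdt<\eps\,.
\]
\end{pro}

\begin{proof}
Three parameters $\tau$, $\kappa$ and $k$ will be chosen, in this order.

\medskip
\noindent\textsc{Step 1} (Regularization in time).

Let $f:=f_0+f_1$ and $u:=S(u_0,f)$, continued with zero source for $t>T$, and let $M:=\|u\|_\infty$. Denote by $u_\tau$, $v_\tau$ and $f_\tau$ the averages of $u$, $u^m$ and $f$ over the time interval $(t,t+\tau)$. Then $v_\tau\in\cX$, $|u_\tau|\le M$, $|\partial_tu_\tau|\le2M/\tau$ and
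\[
\rho\,\partial_tu_\tau=\Delta v_\tau+f_\tau\,.
\]
We fix $\tau$ so small that
\begin{equation}\label{tau}
\left\|\rho u_\tau(0)-\rho u_0\right\|_{H^{-1}}^2+\|f_\tau-f\|_{\cX'}^2+\iint_Q\left(|u_\tau-u|^{m+1}+|v_\tau-u_\tau^m|^p\right)\rho<\eps\,.
\end{equation}
We also fix $\lambda$ and $J$ as in Lemma \ref{lem-cond}, with $\lambda(t)=d$ whenever $f_1(\cdot,t)\not\equiv0$, and we define $\cC$ by \eqref{def-C}.

For $0<\kappa<\delta/2$ consider the layer
\[
\cL:=\left\{(x,t)\in Q:\ |x-y|>\delta\,,\ \lambda(t)\le\sigma(x)<\lambda(t)+\kappa\right\}\subset B_{2d}(y)\times J\,.
\]
At each time it meets each ray issuing from $y$ in an interval of length at most $\kappa$, so that $|\cL|\le C\kappa$. Here and in Step 2, $C$ is independent of $\kappa$. Define
\[
\zeta:=0\quad\text{in }\cC\,,\qquad\zeta:=\frac{\sigma-\lambda}{\kappa}\quad\text{in }\cL\,,\qquad\zeta:=1\quad\text{elsewhere}\,.
\]
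For every $x$ this is a Lipschitz function of $t$, and $|\zeta_t|\le C/\kappa$. Put
\[
q:=f_1-\rho\,\partial_t\!\left[(1-\zeta)\,u_\tau\right].
\]
Then $|q|\le C/\kappa$, and $q$ vanishes a.e.~outside $\{(x,t):t\in I,\ x\in D_{\lambda(t)}\}\cup\cL$.

\medskip
\noindent\textsc{Step 2} (Harmonic approximation outside the conductor).

We claim that there is $g_0\in C_c^\infty(B_{2\delta}(y)\times I)$ such that
\begin{equation}\label{harm}
\iint_{Q\setminus\cC}|G(g_0-q)|^2\rho\le C\kappa\,.
\end{equation}
In the Hilbert space $L^2(Q\setminus\cC,\rho)$, with norm $\|\cdot\|$, let $\xi$ be the component of $Gq$ orthogonal to all the functions $Gg$ with $g\in C_c^\infty(B_{2\delta}(y)\times I)$. It is enough to show that $\|\xi\|\le C\kappa^{1/2}$. Extend $\xi$ by zero to $\cC$ and set $\phi:=G(\rho\,\xi)$. By \eqref{sobolev} and the symmetry of $G$,
\[
\|\nabla\phi\|_{L^2(Q)}\le C\,\|\xi\|\,,\qquad\|\xi\|^2=\iint_Q\phi\,q\,,\qquad\iint_Q\phi\,g=0\quad\forall g\in C_c^\infty(B_{2\delta}(y)\times I)\,.
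\]
Thus $\phi=0$ in $B_{2\delta}(y)\times I$. Moreover, for a.e.~$t\in I$ the function $\phi(t)$ is harmonic in $\cC(t)=D_{\lambda(t)}\setminus\overline B_\delta(y)$. Every component of this set meets $B_{2\delta}(y)$, as one sees by moving along a ray towards $y$. By analyticity, $\phi(t)=0$ in $D_{\lambda(t)}\cup B_{2\delta}(y)$.

It follows that only $\cL$ contributes to $\iint_Q\phi\,q$. It also follows that, on almost every ray issuing from $y$, the function $\phi(t)$ vanishes up to the point where the ray enters $\cL(t)$. Integrating along the rays, and recalling that $\delta<|x-y|<2d$ in $\cL$, we obtain
\[
\|\xi\|^2\le\frac C\kappa\iint_\cL|\phi|\le C\iint_\cL|\nabla\phi|\le C\,|\cL|^{\frac12}\,\|\nabla\phi\|_{L^2(Q)}\le C\kappa^{\frac12}\,\|\xi\|\,,
\]
which proves the claim.

\medskip
\noindent\textsc{Step 3} (An approximate solution vanishing in the conductor).

Set
\[
w:=\zeta\,u_\tau\,,\qquad\psi:=v_\tau+G(g_0-q)\in\cX\,.
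\]
Then $w(0)=u_\tau(0)$, $w=0$ in $\cC$, and by the definition of $q$
\begin{equation}\label{eq-w}
\rho\,w_t=\Delta\psi+f_0+g_0+(f_\tau-f)\,.
\end{equation}
In $Q\setminus\cC$ we have
\[
|\psi-w^m|\le|v_\tau-u_\tau^m|+|G(g_0-q)|+M^m\chi_\cL\,.
\]
Since $p<2$, in view of \eqref{tau} and \eqref{harm} we can fix $\kappa$ so small that
\begin{equation}\label{outside}
\iint_{Q\setminus\cC}|\psi-w^m|^p\rho<2\eps\,.
\end{equation}
We have no control on the size of $\psi$ in $\cC$, but from now on $\psi$ is a fixed function.

\medskip
\noindent\textsc{Step 4} (Switching on the conductor).

Let $z_k$ and $g_k$ be given by Lemma \ref{lem-cond}, and put
\[
w_k:=w+z_k\,,\qquad\psi_k:=\psi+z_k^m\,.
\]
By \eqref{eq-w} and property (i),
\[
\rho\,\partial_tw_k=\Delta\psi_k+f_0+g_0+g_k+(f_\tau-f)+o(1)\qquad\text{in }\cX'\,.
\]
In $\cC$ we have $\cE(w_k,\psi_k-w_k^m)=\cE(z_k,\psi)$. This tends to zero in measure by (ii), and it is dominated by $|\psi|^p\in L^1(Q,\rho)$. In $Q\setminus\cC$ we have
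\[
\psi_k-w_k^m=\psi-w^m+\left[w^m+z_k^m-(w+z_k)^m\right],
\]
and by (iii) the bracket is uniformly bounded and tends to zero a.e. Recalling \eqref{outside}, we deduce that
\[
\limsup_{k\to\infty}\iint_Q\cE(w_k,\psi_k-w_k^m)\,\rho\le2\eps\,.
\]
Lemma \ref{lem-defect} and \eqref{tau} then give
\[
\limsup_{k\to\infty}\iint_Q\left|S(u_0,f_0+g_0+g_k)-w_k\right|^{m+1}\rho\le C(m,T)\,\eps\,.
\]
Outside $B_{2d}(y)\times I$ we have $w_k=u_\tau$. Using \eqref{tau} once more, we see that $g:=g_0+g_k$ with $k$ large satisfies the required estimate with $C(m,T)\,\eps$ in place of $\eps$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Existence and approximation}\label{existence}

\subsection{Approximation in a ball}
We keep the notation of Section \ref{moving}, with $B=B_R$ and $R>1$, and we set $\omega:=B_R\setminus\overline B_{R-1}$.

\begin{pro}\label{pro-ball}
Let $K\subset\overline B_{R-1}\times[0,T)$ be a compact set such that $\R^N\setminus K(t)$ is connected for every $t$. Let $\cV\subset\R^{N+1}$ be an open neighborhood of $K$, let $u^*$ be a bounded solution in $\cV\cap\{t>0\}$, and let $u_0\in L^\infty(B_R)$. Assume that either $\cV\subset\{t>0\}$, or $\cV=V\times(-1,T')$ with $V\subset B_R$ and $u^*(t)\to u_0$ in $L^1(V)$ as $t\to0$. Then for every $\eps>0$ there exists $g\in C_c^\infty(\omega\times(0,T))$ such that
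\[
\left\|S(u_0,g)-u^*\right\|_{L^{m+1}(K,\rho)}<\eps\,.
\]
\end{pro}

\begin{proof}
Set $Q^*:=Q\setminus(K\cup\{x=0\})$. We first prove the statement with a source supported in $Q^*$, and then we move the source to $\omega\times(0,T)$.

\medskip
\noindent\textsc{Step 1} (Cutting off the local solution).

Take $\chi\in C_c^\infty(\cV\cap(B_R\times(-\infty,T)))$ with $0\le\chi\le1$ and $\chi=1$ near $K$. For small $\tau$, the averages $u_\tau$ and $v_\tau$ of $u^*$ and $(u^*)^m$ over $(t,t+\tau)$ are defined near $\supp\chi\cap\{t\ge0\}$. There they satisfy $\Delta v_\tau=\rho\,\partial_tu_\tau$, with $v_\tau$ and $\partial_tu_\tau$ bounded. By the interior energy estimate for Poisson's equation, $\chi v_\tau\in\cX$. Define
\[
w:=\chi\,u_\tau+(1-\chi)\,u_0\,,\qquad\psi:=\chi\,v_\tau+\psi_0\,,\qquad F:=\rho\,w_t-\Delta\psi\in\cX'\,,
\]
where $\psi_0\in C_c^\infty(Q\cap\{\chi<1\})$ is within distance $\tau$ of $w^m-\chi v_\tau$ in $L^p(Q\cap\{\chi<1\},\rho)$. On $\{\chi=1\}$ we have $\psi-w^m=v_\tau-u_\tau^m$. Hence, as $\tau\to0$,
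\[
\psi-w^m\to0\ \text{ in }L^p(Q,\rho)\,,\qquad w(0)\to u_0\ \text{ in }L^2(B_R,\rho)\,,\qquad w\to u^*\ \text{ in }L^{m+1}(K,\rho)\,.
\]

The distribution $F$ vanishes in the interior of $\{\chi=1\}$. So $F=(1-\chi')F$ for some smooth $\chi'$ equal to $1$ near $K$. Since $C_c^\infty(Q\setminus\{x=0\})$ is dense in $\cX'$, multiplication by $1-\chi'$ shows that $F$ is a limit in $\cX'$ of functions in $C_c^\infty(Q^*)$. By Lemma \ref{lem-defect}, there is thus $f\in C_c^\infty(Q^*)$ such that
\begin{equation}\label{step1}
\left\|S(u_0,f)-u^*\right\|_{L^{m+1}(K,\rho)}<\eps/2\,.
\end{equation}

\medskip
\noindent\textsc{Step 2} (Removable sets).

We call an open set $\mathcal N\subset Q$ \emph{removable} if, for all $f_0\in C_c^\infty(Q)$, $f_1\in C_c^\infty(\mathcal N)$ and $\eps'>0$, there is $g\in C_c^\infty(\omega\times(0,T))$ such that
\[
\left\|S(u_0,f_0+g)-S(u_0,f_0+f_1)\right\|_{L^{m+1}(K,\rho)}<\eps'\,.
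\]
Clearly $\omega\times(0,T)$ is removable, and so is any open subset of a removable set. Any union of removable sets is removable: split $f_1$ by a finite partition of unity and replace its pieces one at a time, which is allowed because $f_0$ is arbitrary. In view of \eqref{step1}, it suffices to prove that every point of $Q^*$ has a removable neighborhood.

Fix $t\in(0,T)$. The open set $Q^*(t)=B_R\setminus(K(t)\cup\{0\})$ is connected, because $\R^N\setminus K(t)$ is connected, $K(t)\subset\overline B_{R-1}$ and $N\ge2$. Let $\cG$ be the set of all $x\in Q^*(t)$ such that $(x,t)$ has a removable neighborhood. It is open and it contains $\omega$. We claim that
\begin{equation}\label{chain}
y\in\cG\,,\quad\overline B_{2d}(y)\subset Q^*(t)\,,\quad|x-y|^2<d\,\dist(x,\R y)\qquad\Longrightarrow\qquad x\in\cG\,.
\end{equation}
Indeed, there is a plane $\Pi$, admissible at $y$, that contains the component of $x$ orthogonal to $y$. Then $|\pi(x-y)|\ge\dist(x,\R y)$, whence $x\in D_d(y,\Pi)$. Choose $\delta<d/4$ and an open interval $I\ni t$ so small that $B_{2\delta}(y)\times I$ is removable and $B_{2d}(y)\times I$ does not meet $K$. By Proposition \ref{pro-push}, $D_d(y,\Pi)\times I$ is removable, and \eqref{chain} follows.

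\medskip
\noindent\textsc{Step 3} (Connectedness).

Let $x\in Q^*(t)\cap\overline\cG$, and take $d>0$ such that $\overline B_{3d}(x)\subset Q^*(t)$; in particular $3d<|x|$. Let $x'$ be a point with $x'-x\perp x$ and $|x'-x|=d/2$. Then
\[
\dist(x',\R x)=\frac d2\,,\qquad\dist(x,\R x')=\frac d2\,\frac{|x|}{|x'|}>\frac d4\,,
\]
so that
\[
|x'-x|^2<d\,\dist(x',\R x)\,,\qquad|x-x'|^2<d\,\dist(x,\R x')\,.
\]
The first inequality persists if $x$ is replaced by a sufficiently close point $y\in\cG$. Hence $x'\in\cG$ by \eqref{chain}. The second inequality and \eqref{chain} then give $x\in\cG$. Thus $\cG$ is relatively closed in $Q^*(t)$, and therefore $\cG=Q^*(t)$.
\end{proof}

\subsection{Proof of the existence and approximation theorems}
We now send the sources to infinity, as in the proof of the Mittag-Leffler theorem.

\begin{proof}[Proof of Theorem \ref{thm-runge}]
Let $K\subset\cO$ be compact and let $\eps>0$. We shall construct a global solution $u$ of \eqref{wpme} such that
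\begin{equation}\label{goal}
\iint_K\left|u^m-(u^*)^m\right|\rho\,dxdt\le5\eps\,.
\end{equation}
This is enough. Indeed, letting $K$ exhaust $\cO$ and $\eps\to0$, we obtain a sequence of global solutions whose $m$-th powers converge to $(u^*)^m$ in $L^1_\loc(\cO,\rho)$. By Proposition \ref{pro-moser} the sequence is uniformly bounded on compact subsets of $\cO$, hence it converges to $u^*$ in $\cO$.

By Proposition \ref{pro-hull} we may assume that $\R^N\setminus K(t)$ is connected for every $t$. Fix an integer $n_0\ge1$ with $K\subset B_{n_0}\times(0,n_0)$. For $n\ge n_0$, let $S_n$ be the solution operator in $B_{n+3}\times(0,n+2)$, and let $L_n$ be the corresponding constant in \eqref{L1}, which is nondecreasing in $n$. Set
\[
\omega_n:=B_{n+3}\setminus\overline B_{n+2}\,,\qquad Z_n:=\overline B_n\times[0,n]\,,
\]
\[
\mathsf d_n(u,v):=\sup_{t\in[0,n]}\int_{B_n}|u(t)-v(t)|\,\rho\,dx+\iint_{Z_n}|u^m-v^m|\,\rho\,dxdt\,.
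\]
Choose functions $u_{0,n}\in L^\infty(\R^N)$ such that
\begin{equation}\label{data}
L_n\int_{B_{n+3}}|u_{0,n}-u_0|\,\rho\,dx\le2^{-n}\eps\,.
\end{equation}
We construct inductively $g_n\in C_c^\infty(\omega_n\times(0,n+2))$ in such a way that $u_n:=S_n(u_{0,n},g_n)$ satisfies
\begin{equation}\label{induction}
\iint_K\left|u_{n_0}^m-(u^*)^m\right|\rho\le\eps\,,\qquad\mathsf d_n(u_{n+1},u_n)\le2^{2-n}\eps\qquad\forall n\ge n_0\,.
\end{equation}

By H\"older's inequality, if a function is close in $L^{m+1}(K,\rho)$ to a given bounded function, then the $m$-th powers are close in $L^1(K,\rho)$. Hence $g_{n_0}$ is provided by Proposition \ref{pro-ball}, applied with $K\subset\cV\Subset\cO$. Given $g_n$, let $\tilde u_n:=S_n(u_{0,n+1},g_n)$. By \eqref{L1} and \eqref{data},
\[
\mathsf d_n(\tilde u_n,u_n)\le2^{1-n}\eps\,.
\]
The function $\tilde u_n$ is a bounded solution in $B_{n+2}\times(0,n+2)$ with initial value $u_{0,n+1}$. We apply Proposition \ref{pro-ball} to it, with $R=n+4$, $T=n+3$, the compact set $Z_{n+1}$ and $\cV=B_{n+2}\times(-1,n+2)$. We find $g_{n+1}$ such that
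\[
\iint_{Z_{n+1}}\left|u_{n+1}^m-\tilde u_n^m\right|\rho
\]
is as small as we wish. Both $u_{n+1}$ and $\tilde u_n$ solve the equation without source in $B_{n+1}\times(0,n+1)$, and they have the same initial value. So \eqref{kato}, used with a cut-off $\varphi\in C_c^\infty(B_{n+1})$ equal to $1$ on $B_n$, and the lower bound in \eqref{weight} show that $\mathsf d_n(u_{n+1},\tilde u_n)$ is at most a constant depending on $n$ times this integral. We can thus ensure that $\mathsf d_n(u_{n+1},\tilde u_n)\le2^{1-n}\eps$, which completes the induction.

By \eqref{induction}, there is a function $u$ such that, for all $R,T>0$,
\[
u_n\to u\quad\text{in }C\!\left([0,T];L^1(B_R,\rho)\right),\qquad u_n^m\to u^m\quad\text{in }L^1(B_R\times(0,T),\rho)\,.
\]
Moreover $u(0)=u_0$ by \eqref{data}, and \eqref{goal} holds. Since $u_n$ is a solution in $B_{n+2}\times(0,n+2)$, Proposition \ref{pro-moser} shows that, on each compact subset of $\R^N\times(0,+\infty)$ and for $n$ large, $u_n$ is bounded in $L^\infty$ and $\nabla u_n^m$ is bounded in $L^2$, uniformly in $n$. Hence $u$ is a global solution of \eqref{wpme}.
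\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exi}]
Apply Theorem \ref{thm-runge} with $\cO=\R^N\times(0,+\infty)$. Every constant is a solution in $\cO$, hence a limit of global solutions with initial datum $u_0$. There must therefore be infinitely many of the latter. If $u_0\in L^\infty_\loc(\R^N)$, we take $u_{0,n}:=u_0\,\chi_{B_{n+3}}$ in the previous proof. The last assertion of Proposition \ref{pro-moser} then gives uniform bounds on $u_n$ down to $t=0$.
\end{proof}

\section{Necessity of the topological condition}\label{necessity}

The obstruction is that a hole cannot release an arbitrarily large mass, because of the absolute bound satisfied by solutions in bounded domains.

\begin{proof}[Proof of Theorem \ref{thm-nec}]
Suppose that the closed set $E:=\R^N\setminus\cO(t_0)$ has a compact component. In a locally compact Hausdorff space, a compact component is contained in a compact open subset. Hence there is a bounded open set $V\subset\R^N$ such that $V\cap E$ is compact and nonempty and $\partial V\cap E=\emptyset$. Fix $x_0\in V\cap E$, and take $\varphi\in C_c^\infty(V)$ with $0\le\varphi\le1$ and $\varphi=1$ near $V\cap E$. The closure $\Sigma$ of $\{x\in V:\varphi(x)<1\}$ is a compact subset of $\cO(t_0)$. So there is $\tau>0$ such that $\Sigma\times[t_0-\tau,t_0+\tau]\subset\cO$.

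Let $U_M$ be the Barenblatt solution with initial trace $M\delta_{x_0}$ at time $t_0$, extended by zero for $t<t_0$. It is a solution in $\R^{N+1}\setminus\{(x_0,t_0)\}$, hence in $\cO$. Assume that $U_M$ is the limit in $\cO$ of solutions $u_j$ in $\R^N\times(0,+\infty)$. The convergence is locally uniform, so for large $j$
\[
u_j\le1\quad\text{in }\Sigma\times[t_0-\tau,t_0]\,,\qquad u_j\ge-1\quad\text{in }\Sigma\times[t_0-\tau,t_0+\tau]\,.
\]
Let $V\subset B_R$ and define
\[
\overline U(x,t):=\left[1+c\,(t-t_0+\tau)^{-\frac m{m-1}}\left(2R^2-|x|^2\right)\right]^{\frac1m}.
\]
For $x\in B_R$ and $t>t_0-\tau$ we have
\[
\overline U_t-\Delta\big(\overline U^m\big)\ge\left[2Nc-\frac{(2R^2c)^{1/m}}{m-1}\right](t-t_0+\tau)^{-\frac m{m-1}}\,,
\]
which is nonnegative if $c=c(N,m,R)$ is large. Moreover $\overline U\ge1$, and $\overline U\to+\infty$ uniformly as $t\downarrow t_0-\tau$. Comparing $u_j$ and $-u_j$ with $\overline U$ in $V$, we find a constant $C$, independent of $j$ and $M$, such that $u_j(t_0)\le C$ and $u_j(t_0+\tau)\ge-C$ in $V$. Therefore
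\[
-2C\,|V|\le\int_V\left[u_j(t_0+\tau)-u_j(t_0)\right]\varphi\,dx=\int_{t_0}^{t_0+\tau}\!\!\int_\Sigma u_j^m\,\Delta\varphi\,dxdt\,.
\]
Letting $j\to\infty$ and using the equation for $U_M$, we obtain
\[
-2C\,|V|\le\int_VU_M(t_0+\tau)\,\varphi\,dx-M\le C'M^{\frac2{N(m-1)+2}}-M\,,
\]
with $C'$ independent of $M$. This is impossible if $M$ is large.
\end{proof}

\appendix
\section{Some technical results}\label{app}

The first two results are standard for $\rho\equiv1$. We indicate how they are obtained in the presence of the weight.

\begin{pro}\label{pro-kato}
Let $\Omega$ be a bounded open set. Let $u_1,u_2\in C([t_1,t_2];L^1(\Omega,\rho))$ be bounded functions with $u_i^m\in L^2((t_1,t_2);H^1(\Omega))$, such that
\[
\rho\,\partial_tu_1-\Delta(u_1^m)\le f\le\rho\,\partial_tu_2-\Delta(u_2^m)\qquad\text{in }\mathcal D'(\Omega\times(t_1,t_2))
\]
for some bounded $f$. Then, for every nonnegative $\varphi\in C_c^\infty(\Omega)$ and every $t\in[t_1,t_2]$,
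\begin{equation}\label{kato}
\int_\Omega(u_1-u_2)_+(t)\,\varphi\,\rho\le\int_\Omega(u_1-u_2)_+(t_1)\,\varphi\,\rho+\int_{t_1}^t\!\int_\Omega(u_1^m-u_2^m)_+\,\Delta\varphi\,.
\end{equation}
If in addition $(u_1^m-u_2^m)_+\in L^2((t_1,t_2);H^1_0(\Omega))$, then \eqref{kato} holds with $\varphi\equiv1$.
\end{pro}

\begin{proof}
Inequality \eqref{kato} is proved by doubling the time variable, as in \cite{Otto}. One tests the inequalities for $u_1(x,t)$ and for $u_2(x,t')$ with
\[
\min\left\{1,\ \eps^{-1}\left(u_1^m(x,t)-u_2^m(x,t')\right)_+\right\}\Phi(x,t,t')\,,\qquad\Phi\ge0\,,
\]
and subtracts them. The time derivatives are handled by a convexity inequality that holds pointwise in $x$, and is thus unaffected by the factor $\rho(x)$. One then discards the nonnegative term containing $|\nabla u_1^m-\nabla u_2^m|^2$, lets $\eps\to0$, and finally lets $\Phi$ concentrate on $t'=t$.

For the last assertion, write the last term of \eqref{kato} as $-\iint\langle\nabla(u_1^m-u_2^m)_+,\nabla\varphi\rangle$. By density we may then take $\varphi=\min\{j\,\varphi_0,1\}$, where $\varphi_0\in H^1_0(\Omega)$ solves $-\Delta\varphi_0=1$. This function is superharmonic, so that term is nonpositive, and it increases to $1$ as $j\to\infty$.
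\end{proof}

\begin{pro}\label{pro-moser}
Let $u$ be a bounded solution in $\mathcal Q:=B_{2a}(x_0)\times(t_0,t_2)$. Then, for every nonnegative $\eta\in C_c^\infty(\mathcal Q)$,
\begin{equation}\label{caccioppoli}
\iint_{\mathcal Q}\eta^2\,|\nabla u^m|^2\le C(m)\iint_{\mathcal Q}\left(|u|^{2m}\,|\nabla\eta|^2+|u|^{m+1}\,\eta\,|\eta_t|\,\rho\right).
\end{equation}
Moreover, for every $t_1\in(t_0,t_2)$,
\begin{equation}\label{sup}
\|u\|_{L^\infty(B_a(x_0)\times(t_1,t_2))}\le C\left(\Lambda+\iint_{\mathcal Q}|u|^m\rho\right)
\end{equation}
with $\Lambda=1$ and $C$ independent of $u$. If $u(t)$ converges in $L^1$ as $t\downarrow t_0$ to a function $u(t_0)$, then \eqref{sup} also holds for $t_1=t_0$, with $\Lambda=1+\|u(t_0)\|_\infty$.
\end{pro}

\begin{proof}
We test the equation with $|u|^{q-2}u\,\eta^2$, where $q\ge m+1$; this is justified by averaging in time. The case $q=m+1$ gives \eqref{caccioppoli}.

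For $\ell\in[0,1]$, let $\mathcal Q_\ell$ be the cylinders that interpolate linearly between $\mathcal Q_0=B_a(x_0)\times(t_1,t_2)$ and $\mathcal Q_1=\mathcal Q$, and put
\[
Y(q,\ell):=\Lambda^q+\iint_{\mathcal Q_\ell}|u|^{q+m-1}\rho\,.
\]
Given $\ell<\ell'$, we take for $\eta$ a cut-off between $\mathcal Q_\ell$ and $\mathcal Q_{\ell'}$, independent of time if $t_1=t_0$. As $\rho$ is bounded from below in $\mathcal Q$, we get
\[
\sup_t\int\eta^2\,|u|^q\rho\,dx+\iint\left|\nabla\!\left(\eta\,|u|^{\frac{q+m-1}2}\right)\right|^2\le\frac{C\,q^2}{(\ell'-\ell)^2}\,Y(q,\ell')\,.
\]
By H\"older's inequality and \eqref{sobolev}, with $\mu:=2-1/s>1$,
\[
Y(\mu q,\ell)\le\left[\frac{C\,q^2}{(\ell'-\ell)^2}\,Y(q,\ell')\right]^\mu.
\]
We iterate this inequality starting from $q=m+1$. Setting $M(\ell):=\|u\|_{L^\infty(\mathcal Q_\ell)}$, we find $b>0$ such that
\[
M(\ell)^{m+1}\le\frac{C}{(\ell'-\ell)^b}\,Y(m+1,\ell')\le\frac{C}{(\ell'-\ell)^b}\left(\Lambda^{m+1}+M(\ell')^m\iint_{\mathcal Q}|u|^m\rho\right).
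\]
By Young's inequality,
\[
M(\ell)\le\frac12\,M(\ell')+\frac{C}{(\ell'-\ell)^{b}}\left(\Lambda+\iint_{\mathcal Q}|u|^m\rho\right).
\]
Since $M(1)<+\infty$, a further iteration along $\ell_j=1-\theta^j$, with $\theta\in(0,1)$ and $2\theta^b>1$, yields \eqref{sup}.
\end{proof}

\begin{pro}\label{pro-hull}
Let $\cO$ satisfy \eqref{J} and let $K\subset\cO$ be compact. Then there is a compact set $\widehat K$ such that $K\subset\widehat K\subset\cO$ and $\R^N\setminus\widehat K(t)$ is connected for every $t$.
\end{pro}

\begin{proof}
Let $\widehat K(t)$ be the union of $K(t)$ and of the bounded components of $\R^N\setminus K(t)$. Since $N\ge2$, its complement is connected. The set $\widehat K$ is bounded. It is also closed, because a path joining $x$ to infinity outside $K(t)$ stays at positive distance from $K(t')$ for all $t'$ close to $t$. Finally, let $V$ be a bounded component of $\R^N\setminus K(t)$. As $\partial V\subset K(t)\subset\cO(t)$, the set $V\setminus\cO(t)$ is compact and relatively open in $\R^N\setminus\cO(t)$. If it were nonempty, it would contain a compact component of $\R^N\setminus\cO(t)$, against \eqref{J}. Hence $\widehat K\subset\cO$.
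\end{proof}

\end{document}
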